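# Reflected and multivalued equations are pathwise well posed for Brownian motion, and for no other fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $dx\in b(x)\,dt+\sigma(x)\,dw-A(x)\,dt$, where $A$ is a maximal monotone operator or a normal reflection. For almost every Brownian rough path we prove that there is exactly one solution from every initial point, and that the solution map is Hölder continuous at that path. Wong–Zakai, approximate continuity and support theorems follow for the whole flow. We then show that smoother noise destroys uniqueness. One explicit equation with smooth coefficients, reflected in a compact convex subset of $\mathbb R^6$, almost surely has a continuum of solutions when driven by fractional Brownian motion of any Hurst index $H>1/2$. This answers in the negative the uniqueness question for reflected Young equations in convex domains.

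## 1. Introduction

Consider, on the time interval $[0,1]$,
$$dx_t=b(x_t)\,dt+\sigma(x_t)\,dw_t-dk_t,\qquad dk_t\in A(x_t)\,dt. \tag{1}$$
When $A=0$, Lyons' universal limit theorem says that $x$ is a continuous function of the rough path above $w$. The Stroock–Varadhan support theorem is a corollary [LQZ]. We ask whether this survives the constraint.

### Previous results

*Brownian noise.* Itô solutions exist and are unique [T, LS, Sa, C]. Ren and Xu [RX] proved a support theorem when $A=\partial\varphi$ and $\varphi$ is bounded on its closed domain. For reflection in nonsmooth domains, Aida and Sasaki [AS] proved Wong–Zakai convergence. Ren and Wu [RW] proved approximate continuity and the support theorem.

*Pathwise theory.* Solutions of reflected Young and rough equations exist [A1, A2, CMR], and Aida [A2] proved continuity of the solution map at smooth paths. Uniqueness is known for Young equations in boxes and orthants [FS], and for rough equations in dimension one [DGHT]. Gassiat [G] showed that it fails in a half-plane for fractional Brownian motion with $H<1/2$.

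Uniqueness and continuity were raised as problems in [A1], [A2], [CMR] and [G]. To my knowledge two basic cases remained open: the Brownian rough path in dimension above one, and Young signals in general convex domains. We settle both.

### Setting

We allow either of two constraints on $\mathbb R^d$. In each we say when a continuous pair $(x,k)$, with $x$ valued in $D$ and $k$ of bounded variation, is *admissible*. Write $f_{st}=f_t-f_s$, and let $V_{st}(k)$ be the total variation of $k$ on $[s,t]$.

**(M)** $A$ is maximal monotone, its domain has nonempty interior, and $D$ is the closure of the domain. Admissibility means $\langle x_t-p_t,\,dk_t-q_t\,dt\rangle\ge0$ for every continuous path $(p,q)$ in the graph of $A$. This includes reflection in any closed convex set with interior.

**(R)** $D$ is the closure of a domain satisfying Saisho's conditions (A) and (B). Condition (A) says that every boundary point has an inward unit normal, and that every such normal is realized by an exterior ball of fixed radius. Condition (B) says that there are $r_1,c_0>0$ such that, within distance $r_1$ of any boundary point, all inward unit normals have inner product at least $c_0$ with one unit vector. Admissibility means that $dk$ is carried by $\{x_t\in\partial D\}$ and that $-dk/dV(k)$ is an inward unit normal at $x_t$. This includes all bounded $C^2$ domains.

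The drift $b$ is bounded and Lipschitz, and $\sigma=(\sigma_1,\dots,\sigma_{d'})$ is $C_b^2$. Fix $\alpha\in(1/3,1/2)$. A rough path is a pair $\mathbf w=(w,\mathbb w)$ with $\mathbb w_{st}=\mathbb w_{su}+\mathbb w_{ut}+w_{su}\otimes w_{ut}$ and
$$\|\mathbf w\|_\alpha=\sup_{s<t}\frac{|w_{st}|}{(t-s)^\alpha}+\sup_{s<t}\frac{|\mathbb w_{st}|}{(t-s)^{2\alpha}}<\infty .$$
Put $\rho(\mathbf w,\mathbf v)=\sup_{s<t}\big(|w_{st}-v_{st}|+|\mathbb w_{st}-\mathbb v_{st}|\big)$.

The *input* of an admissible pair is $m=x+k$. The pair is a *solution* of (1) driven by $\mathbf w$ if $k$ starts at $0$ and the remainders
$$R_{st}=m_{st}-b(x_s)(t-s)-\sigma(x_s)w_{st}-\sum_{i,j}(D\sigma_j\,\sigma_i)(x_s)\,\mathbb w^{ij}_{st}$$
satisfy $\sum_{[s,t]\in\mathcal P}|R_{st}|\to0$ as the mesh of the partition $\mathcal P$ tends to $0$.

This is a weak form of Davie's definition [D], and it includes the solutions of [A1, A2, DGHT]. If $w$ is Hölder of order above $1/2$, we use its canonical lift. The definition then says that (1) holds with a Young integral.

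### Results

**Theorem A.** *Assume (M) or (R), and let $\mathbf W$ be the Stratonovich Brownian rough path. There is $\theta=\theta(\alpha)>0$ such that, almost surely, the following hold.*

1. *For every $x\in D$, equation (1) driven by $\mathbf W$ has a solution $(X^x,K^x)$ on $[0,1]$ starting from $x$. From every initial time and point there is at most one solution.*
2. *For every $L$ there are $C,\eta_0>0$ with the following property. Let $|x|\le L$ and $\|\mathbf v\|_\alpha\le L$. Let $(y,l)$ be any solution driven by $\mathbf v$ with $\eta:=|y_0-x|+\rho(\mathbf v,\mathbf W)\le\eta_0$. Then*
$$\|y-X^x\|_\infty+\|l-K^x\|_\infty\le C\eta^\theta .$$

*For each $x$, the process $(X^x,K^x)$ is a version of the usual Stratonovich solution.*

No adaptedness is required of $x$, $\mathbf v$ or $y$. The null set may depend on the equation.

Let $\mathcal X$ be the flow $(x,t)\mapsto(X^x_t,K^x_t)$, an element of $C(D\times[0,1];\mathbb R^{2d})$ with the topology of locally uniform convergence. Let $\mathcal X^f$ be the flow driven by a Lipschitz path $f$ with $f_0=0$.

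**Corollary A.** *Assume (M) or (R).*

1. *If $W^n$ are the dyadic piecewise linear interpolations of $W$, then $\mathcal X^{W^n}\to\mathcal X$ almost surely.*
2. *For $f\in C^2$ and every neighbourhood $U$ of $\mathcal X^f$, we have $\mathbb P(\mathcal X\in U\mid\|W-f\|_\infty<\varepsilon)\to1$ as $\varepsilon\downarrow0$.*
3. *The support of the law of $\mathcal X$ is the closure of $\{\mathcal X^f: f\text{ smooth}\}$.*

In particular the support theorem of [RX] holds for every operator in (M), and for all initial points at once.

For the second theorem, write points of $\mathbb R^6$ as $(\tau,a,z,y)\in\mathbb R\times\mathbb R^2\times\mathbb R^2\times\mathbb R$, and let
$$D=\left\{|\tau|\le2,\quad a_2\ge0,\quad \tfrac12|a+z|^2\le y,\quad \tfrac12|a-z|^2\le y,\quad y\le1\right\}.$$
This set is compact and convex, with nonempty interior. Let $g(t)=e^{-1/t^2}$ and $\delta(t)=e^{-1/t}$ for $t>0$, and let both vanish for $t\le0$. For a scalar signal $w$, consider normal reflection in $D$ of the system
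$$\begin{aligned}
d\tau&=dt,& da_1&=(g\delta^2)'(\tau)\,dt,& dz_1&=z_1\,dw,\\
dy&=-dt,& da_2&=g(\tau)\,dw-2g'(\tau)\,dt,& dz_2&=0,
\end{aligned}\tag{2}$$
started at the origin. After a cutoff outside $D$, the coefficients are $C_b^\infty$.

**Theorem B.** *Let $w$ be a fractional Brownian motion with Hurst index $H\in(1/2,1)$.*

1. *Almost surely, for every $c\ge0$, the reflected Young equation (2) has a solution with $|z_t|/g(t)^2\to c$ as $t\downarrow0$.*
2. *Pathwise uniqueness and uniqueness in law both fail among non-anticipating weak solutions.*

*The conclusion of part 1 also holds for the deterministic path $w_t=t^{-10}e^{-1/t}\sin(e^{1/t})$, which is Hölder of every order below $1$.*

Here *non-anticipating* means that, for each $t$, the solution on $[0,t]$ is conditionally independent of $w$ given $w|_{[0,t]}$.

Together with Gassiat's theorem for $H<1/2$, these results give a dichotomy.

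> Almost sure uniqueness holds for all reflected equations with smooth coefficients in convex domains, driven by fractional Brownian motion, if and only if $H=1/2$.

Gassiat conjectured that enough regularity of the signal restores uniqueness, and noted that this would make rough path methods available for classical reflected SDEs. Theorem A gives that consequence. Theorem B shows that, in general convex domains, it cannot be obtained from any Hölder exponent below $1$. His regularity conjecture for smooth domains is not decided here.

The proof of Theorem A compares an arbitrary solution with an almost Lipschitz flow. This device comes from Shaposhnikov's proof [Sh] of Davie's uniqueness theorem; see also [ABS]. The obstacle here is that the one-step errors are not known to be $o(h)$, and in case (M) solutions need not even be Hölder. We instead bound each error by $h^\kappa$ times an additive quantity.

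## 2. Deterministic estimates

We treat (M) first. The changes for (R) are in §3.3.

We use three facts from Cépa [C]. First, any two admissible pairs satisfy
$$\langle x-x',\,dk-dk'\rangle\ge0. \tag{3}$$
Second, there are $x_*\in\mathbb R^d$ and $c_1,c_2>0$ such that every admissible pair satisfies
$$\int_s^t\langle x_u-x_*,dk_u\rangle\ge c_1V_{st}(k)-c_2\int_s^t(1+|x_u-x_*|)\,du. \tag{4}$$
Third, the Itô equation with Lipschitz coefficients has a pathwise unique strong solution.

In this section $\|\mathbf w\|_\alpha\le L$, and constants depend only on $L$, $\alpha$ and the equation.

**Lemma 1.** *A solution satisfies, with $h=t-s$,*
$$|R_{st}|\le C\big(h^{3\alpha}+h^\alpha V_{st}(k)\big),\qquad |m_{st}|\le Ch^\alpha\big(1+V_{st}(k)\big). \tag{5}$$
*For a given $[s,t]$, it suffices that the sums $S_n$ of $|R|$ over its subdivision into $2^n$ equal intervals tend to $0$.*

*Proof.* For $s<u<t$, Chen's relation gives
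$$\begin{aligned}R_{st}-R_{su}-R_{ut}={}&(b(x_u)-b(x_s))(t-u)+\big((D\sigma\,\sigma)(x_u)-(D\sigma\,\sigma)(x_s)\big)\mathbb w_{ut}\\&+\big(\sigma(x_u)-\sigma(x_s)-D\sigma(x_s)\sigma(x_s)w_{su}\big)w_{ut}.\end{aligned}$$
Write $x_{su}=\sigma(x_s)w_{su}+r$, where $|r|\le Ch^{2\alpha}+V_{su}(k)+|R_{su}|$. Apply Taylor's formula to $\sigma(x_s+\sigma(x_s)w_{su})$, and use the Lipschitz bounds for $r$. The display is then at most $C(h^{3\alpha}+h^\alpha|r|)$ in norm. With $h_n=2^{-n}h$, this yields
$$S_n\le(1+Ch_n^\alpha)S_{n+1}+C\big(2^nh_n^{3\alpha}+h_n^\alpha V_{st}(k)\big).$$
The product $\prod_n(1+Ch_n^\alpha)$ is bounded, $3\alpha>1$, and $S_n\to0$. Iteration gives the first bound, and the second follows. ∎

Conversely, an admissible pair satisfying (5) for all $s<t$ is a solution.

**Lemma 2.** *There is $h_0>0$ such that every solution with $|x_s|\le L$ satisfies, for $h=t-s\le h_0$,*
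$$\sup_{[s,t]}|x|+V_{st}(k)\le C,\qquad V_{st}(k)\le C\big(|k_{st}|+h\big). \tag{6}$$
*In particular, if $|x|\le L$ throughout, the total variation of $k$ is at most $C$.*

*Proof.* Let $r=L+|x_*|$. Suppose that $|m_{su}|\le c_1/2$ and $|x_u-x_*|\le r+1$ for all $u\in[s,t]$. Since $x_u-m_{su}=x_s-k_{su}$, inequality (4) gives
$$\tfrac12|x_s-x_*|^2-\tfrac12|x_s-x_*-k_{st}|^2=\int_s^t\langle x_u-x_*-m_{su},dk_u\rangle\ge\tfrac{c_1}2V_{st}(k)-Ch .$$
The left side is at most $\min(r^2/2,\ r|k_{st}|)$, so (6) holds on $[s,t]$.

Now (5) gives $|m_{st}|\le Ch^\alpha$, and the display gives $|x_t-x_*|\le r+Ch^\alpha$. For small $h_0$ these bounds strictly improve both suppositions. By continuity the suppositions hold whenever $h\le h_0$. ∎

The next estimate goes back to Tanaka [T].

**Lemma 3.** *Take two admissible pairs on an interval, with $k$ and $k'$ starting at $0$. Let $\Delta=\|m-m'\|_\infty$ and $V=V(k)+V(k')$. Then*
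$$\|k-k'\|_\infty^2\le C\Delta V,\qquad \|x-x'\|_\infty\le\Delta+\|k-k'\|_\infty .$$

*Proof.* By (3), $\frac12d|k-k'|^2\le\langle m-m',\,dk-dk'\rangle$. The second bound follows from $x=m-k$. ∎

**Lemma 4.** *Suppose $\|\mathbf w^n\|_\alpha\le L$ and $\rho(\mathbf w^n,\mathbf w)\to0$. A uniform limit of solutions driven by $\mathbf w^n$ is a solution driven by $\mathbf w$.*

*Proof.* The variations are bounded by Lemma 2, so the Stieltjes integrals defining admissibility converge. By (5), $\sum_{\mathcal P}|R^n|\le C|\mathcal P|^{3\alpha-1}$, and this bound passes to the limit. ∎

## 3. Proof of Theorem A

### 3.1. A flow gives uniqueness and continuity

A *good flow* for $\mathbf w$ is a family of solutions $(\Phi_{s,\cdot}(x),\Lambda_{s,\cdot}(x))$ on $[s,1]$ starting from $x$, indexed by dyadic $s$ and $x\in D$, with two properties.

- **(a)** $\Phi_{u,t}\circ\Phi_{s,u}=\Phi_{s,t}$ for dyadic $s\le u$ and all $t\ge u$.
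- **(b)** For all $r,\varepsilon>0$ and $\beta\in(0,1)$ there is $C$ such that
$$\sup_t|\Phi_{s,t}(x)-\Phi_{s,t}(x')|\le C\,2^{\varepsilon n}|x-x'|^\beta$$
for all $n\ge0$, $s\in2^{-n}\mathbb Z\cap[0,1]$ and $|x|,|x'|\le r$.

**Proposition 5.** *If $\mathbf w$ has a good flow, then conclusions 1 and 2 of Theorem A hold for $\mathbf w$, with $(X^x,K^x)=(\Phi_{0,\cdot}(x),\Lambda_{0,\cdot}(x))$.*

*Proof.* Put $\kappa=(3\alpha-1)/2$, so that $0<2\kappa<\alpha$. Let $x,\mathbf v,(y,l),\eta$ be as in conclusion 2. By (b), there is $r$ such that $\|X^x\|_\infty\le r-2$ for all $|x|\le L$. We work up to the first time $|y|$ reaches $r$. Then $V(l)\le C$ by Lemma 2.

Take a small $h=2^{-n}$ with $\eta\le h^{3\alpha}$. Let $t_i=ih$, and let $I_i$ be the part of $[t_i,t_{i+1}]$ inside the time interval considered. On $I_i$ let $(x^i,k^i)$ be the flow solution started from $y_{t_i}$ at time $t_i$. By Lemma 2 these solutions stay in a fixed ball. Put
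$$p_i=h+V_{I_i}(l),\qquad q_i=p_i+V_{I_i}(k^i).$$
Then $\sum_i p_i\le C$.

*One-step errors.* The pairs $(x^i,k^i)$ and $(y,l-l_{t_i})$ start at the same point. By (5), their inputs differ on $I_i$ by at most
$$C(\eta+h^{3\alpha}+h^\alpha q_i)\le Ch^{2\kappa}q_i .$$
Lemma 3 gives
$$e_i:=\sup_{t\in I_i}\big(|y_t-x^i_t|+|l_t-l_{t_i}-k^i_t|\big)\le Ch^\kappa q_i .$$
The second bound in (6) controls the variation of $k^i$ by its net increment. That increment is at most $p_i+e_i$. Hence $q_i\le Cp_i+Ch^\kappa q_i$, so $q_i\le Cp_i$ for small $h$. Therefore
$$\sum_ie_i\le Ch^\kappa. \tag{7}$$

*Telescoping.* For $t\in I_j$, property (a) gives
$$y_t-\Phi_{0,t}(y_0)=y_t-x^j_t+\sum_{i<j}\Big(\Phi_{t_{i+1},t}(y_{t_{i+1}})-\Phi_{t_{i+1},t}(x^i_{t_{i+1}})\Big).$$
By (b), Hölder's inequality and (7), the right side is at most $Ch^{\kappa\beta-\varepsilon-(1-\beta)}$. Choose $\beta$ and $\varepsilon$ so that this exponent is at least $\kappa/2$. Also $|\Phi_{0,t}(y_0)-\Phi_{0,t}(x)|\le C\eta^\beta$.

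Take $h$ comparable to $\eta^{1/(3\alpha)}$, or let $h\to0$ if $\eta=0$. We obtain
$$\|y-X^x\|_\infty\le C\eta',\qquad \eta':=\eta^{\kappa/(6\alpha)}.$$
For small $\eta_0$ the right side is below $1$, so $|y|$ never reaches $r$.

Next expand the inputs of $(y,l)$ and $(X^x,K^x)$ over a uniform partition with about $1/h'$ intervals, using (5). They differ by at most $C(\eta'/h'+h'^{2\kappa})$. Take $h'=\sqrt{\eta'}$, or let $h'\to0$ if $\eta=0$. This proves conclusion 2 with $\theta=\kappa^2/(6\alpha)$.

*Uniqueness.* The same argument with $\eta=0$ works from any dyadic time $u$. Thus every solution driven by $\mathbf w$ satisfies $y_t=\Phi_{u,t}(y_u)$ for $t\ge u$.

Let $y,y'$ start from the same point at an arbitrary time $s$, and let $u$ be the first point of $h\mathbb Z$ after $s$. Lemmas 1–3 give $|y_u-y'_u|\le Ch^{\alpha/2}$. By (b), $|y_t-y'_t|\le Ch^{\alpha\beta/2-\varepsilon}$ for $t\ge u$. Choose $\varepsilon<\alpha\beta/2$ and let $h\to0$. Then $y=y'$, and the equation determines $l$ from $y$. ∎

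### 3.2. Brownian motion has a good flow

Let $(X^{s,x},K^{s,x})$ be the Itô solution from $(s,x)$ with the bounded Lipschitz drift $\tilde b=b+\frac12\sum_jD\sigma_j\,\sigma_j$. Apply Itô's formula to $|X^{s,x}-X^{s,x'}|^2$ and discard the constraint term using (3). The Burkholder–Davis–Gundy (BDG) and Gronwall inequalities give, for $p\ge2$ and uniformly in $s$,
$$\mathbb E\big[\|X^{s,x}-X^{s,x'}\|_\infty^p+\|K^{s,x}-K^{s,x'}\|_\infty^p\big]\le C_p|x-x'|^p. \tag{8}$$
The bound for $K$ follows from the bound for $X$ and the equation.

Kolmogorov's theorem provides versions $(\Phi,\Lambda)$ that are continuous in $x$. Their $\beta$-Hölder constants $H_s$ on $D\cap\{|x|\le r\}$ have all moments, bounded uniformly in $s$. Hence
$$\mathbb P\Big(\max_{s\in2^{-n}\mathbb Z\cap[0,1]}H_s>2^{\varepsilon n}\Big)\le C_p\,2^{n-\varepsilon np}.$$
For large $p$, Borel–Cantelli gives (b). Pathwise uniqueness gives (a) almost surely for each $x$, and continuity gives it for all $x$ at once.

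It remains to show that these processes are solutions in the rough sense. Fix the initial time and point. Itô's formula for $|X-x_*|^2$, together with (4), gives $\mathbb EV(K)<\infty$. For the Stratonovich lift,
$$R_{st}=\int_s^t\big(\tilde b(X_u)-\tilde b(X_s)\big)du+\int_s^t\big(\sigma(X_u)-\sigma(X_s)-D\sigma(X_s)\sigma(X_s)W_{su}\big)dW_u .$$
Put $h=t-s$ and $\bar V=\mathbb EV_{st}(K)$. Three successive uses of the BDG inequality in $L^1$ give
$$\mathbb E\sup_{u\in[s,t]}|X_{su}|\le C(h^{1/2}+\bar V),\qquad \mathbb E\sup_{u\in[s,t]}|X_{su}-\sigma(X_s)W_{su}|\le C(h+\bar V),$$
$$\mathbb E|R_{st}|\le Ch^{1/2}(h+\bar V).$$
So the sums in Lemma 1 satisfy $\mathbb ES_n\le C2^{-n/2}$, and $S_n\to0$ almost surely.

Thus (5) holds almost surely for all rational $s<t$, and by continuity for all $s<t$. This proves the claim for all dyadic initial times and a countable dense set of initial points. Lemma 4 extends it to all initial points. Proposition 5 now proves Theorem A in case (M).

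### 3.3. Case (R)

We use the following published facts. The solution of the Skorokhod problem is unique and depends continuously on the input in the uniform norm, and the Itô equation has a pathwise unique strong solution [Sa]. Moreover, by [A1, §2],
$$V_{st}(k)\le C\operatorname{osc}_{[s,t]}m\quad\text{if the $(1/\alpha)$-variation of $m$ on $[s,t]$ is at most }1. \tag{9}$$
Condition (A) replaces (3) by
$$\langle x-x',dk-dk'\rangle\ge-c_3|x-x'|^2\,\big(dV(k)+dV(k')\big). \tag{10}$$

Lemma 1 is unchanged. For Lemma 2, note that $m$ is $\alpha$-Hölder with constant $C$ as long as $V_{st}(k)\le1$. By (9) and continuity, $V_{st}(k)+\operatorname{osc}_{[s,t]}x\le Ch^\alpha$ for $h\le h_0$. For small $h_0$, condition (B) then gives $c_0V_{st}(k)\le|k_{st}|$.

In Lemma 3, (10) and Gronwall's inequality give
$$\|k-k'\|_\infty^2\le(2\Delta V+4c_3\Delta^2V)\,e^{4c_3V}.$$
This suffices, because the lemma is only used with $\Delta$ and $V$ bounded. In Lemma 4, admissibility of the limit follows from continuity of the Skorokhod map. Proposition 5 uses only these four lemmas.

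For §3.2 we need $\mathbb EV(K)<\infty$ and (8). Let $T_0$ be the initial time, and let $T_{i+1}$ be the first time the $(1/\alpha)$-variation of $X+K$ on $[T_i,\cdot\,]$ reaches $1$. The coefficients are bounded, so the $\alpha$-Hölder constant of $X+K$ on $[T_i,T_i+1]$ has conditional mean at most $C$. Hence
$$\mathbb P(T_{i+1}-T_i\le h\mid\mathcal F_{T_i})\le Ch^\alpha .$$
It follows that $\mathbb E[e^{-\lambda(T_{i+1}-T_i)}\mid\mathcal F_{T_i}]\le q(\lambda)$, with $q(\lambda)\to0$ as $\lambda\to\infty$. Therefore $\mathbb P(T_n\le1)\le e^\lambda q(\lambda)^n$. By (9), $V(K)$ has all exponential moments, uniformly in the initial data.

By (10), the argument for (8) applies to $e^{-c_3(V(K)+V(K'))}(X-X')$, where the variations are taken up to the current time. The Cauchy–Schwarz inequality removes the weight. This proves (8) and completes the proof of Theorem A. ∎

### 3.4. Proof of Corollary A

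For a Lipschitz driver $f$, solutions exist by [B, C] in case (M) and by [A1] in case (R). They are Lipschitz in the initial point, by Gronwall's inequality and (3), or (9) and (10). So $f$ has a good flow, and Proposition 5 applies to it.

We use two facts about the Brownian rough path [FV, Chapter 13], the second due to [FLS]:

- The lifts of $W^n$ converge almost surely to $\mathbf W$ in the $\alpha$-Hölder rough path metric.
- For $f\in C^2$, conditionally on $\|W-f\|_\infty<\varepsilon$, the path $\mathbf W$ converges in probability to the lift of $f$ in that metric as $\varepsilon\downarrow0$.

Part 1 follows from the first fact and Theorem A. Part 2 follows from the second fact and Proposition 5 at $f$.

By part 1, the support lies in the closure of the flows with Lipschitz drivers. By mollification and Proposition 5, smooth drivers give the same closure. Part 2 gives the reverse inclusion. ∎

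## 4. Proof of Theorem B

We first describe the mechanism. The two paraboloids bounding $D$ meet along $\{\langle a,z\rangle=0\}$, and the drift of $y$ presses the solution into this crease. If $|z|\ll|a|$, reflection keeps $z$ almost perpendicular to $a$. For signals smoother than Brownian motion, it does so with almost no loss of length.

Meanwhile $a_2/g$ is essentially $w$ with a strong negative drift, reflected at $0$. Its zeros turn $z$ away from the noisy coordinate $z_1$ exactly when $w$ falls fastest. So $\log|z|$ gains the local time of $a_2/g$, which is infinite near $t=0$.

Reflecting the signal against a strong drift is also a feature of Gassiat's example [G], and the gain is analogous to fractional arbitrage [R]. The almost lossless rotation in the crease is what works above $H=1/2$.

### 4.1. The main estimate

Let $w$ be $\gamma$-Hölder with constant $L$, where $1/2<\gamma<1$. Call $t\in(0,1]$ *bad* if
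$$\max_{0\le r\le\delta(t)}(w_t-w_{t-r})\le t^{-4}\delta(t).$$
This makes sense because $\delta(t)\le t/2$. Set
$$I(t)=\int_0^ts^{-3}\,\mathbf 1_{\{s\text{ is bad}\}}\,ds .$$

**Proposition 6.** *Suppose $I(1)<\infty$, and let $c>0$. There are $T,C>0$ with the following property. Let $0<t_0<T$. Let $v$ be a $C^1$ path with $\gamma$-Hölder constant at most $L$ and $\|v-w\|_\infty\le Lg(t_0)$. Start the reflected system (2), driven by $v$, at time $t_0$ from*
$$\tau=t_0,\qquad a=\big((g\delta^2)(t_0),0\big),\qquad z=\big(0,cg(t_0)^2\big),\qquad y=\tfrac12(|a|^2+|z|^2). \tag{11}$$
*Then*
$$\Big|\log\frac{|z_t|}{c\,g(t)^2}\Big|\le C\big(t+I(t)\big),\qquad t_0\le t\le T. \tag{12}$$

*Proof.* Constants depend only on $c,\gamma,L$. We decrease $T$ finitely many times, depending on these and on the function $I$, but never on $t_0$ or $v$.

Since $v$ is $C^1$, the solution is unique and absolutely continuous, and $\dot k$ lies in the normal cone of $D$ almost everywhere [B]. All calculus below is therefore classical. Clearly $\tau_t=t$.

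Define continuous angles, both zero at $t_0$, by
$$a=|a|(\cos\psi,\sin\psi),\qquad z=|z|(-\sin\vartheta,\cos\vartheta).$$
Put $\chi=\psi-\vartheta$, so that $\langle a,z\rangle=|a||z|\sin\chi$. We work on the maximal interval $[t_0,T^*]\subset[t_0,T]$ on which
$$\frac c2\le\frac{|z|}{g^2}\le2c,\qquad\frac12\le\frac{a_1}{g\delta^2}\le2,\qquad y\le g^2,\qquad|\chi|\le\frac12. \tag{13}$$
These inequalities are strict at $t_0$. We shall prove (12) on $[t_0,T^*]$ and show that they remain strict, which forces $T^*=T$. Note that $\psi\in[0,\pi/2)$.

Only the constraints $a_2\ge0$ and $\frac12|a\pm z|^2\le y$ can be active. Their gradients are linearly independent because $a_1>0$. Let $\ell^0,\ell^\pm$ be the corresponding nondecreasing multipliers, zero at $t_0$. Put $\ell=\ell^++\ell^-$ and $\nu=\ell^+-\ell^-$. The equations are
$$\begin{aligned}
da_1&=(g\delta^2)'\,dt-a_1\,d\ell-z_1\,d\nu,\\
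da_2&=g\,dv-2g'\,dt-a_2\,d\ell-z_2\,d\nu+d\ell^0,\\
dz&=(z_1,0)\,dv-z\,d\ell-a\,d\nu,\\
dy&=-dt+d\ell .
\end{aligned}\tag{14}$$
Here $|d\nu|\le d\ell$, and $d\ell^0$ is carried by $\{a_2=0\}$. If $\chi>0$, then $|a-z|<|a+z|$, so the minus constraint is inactive. The case $\chi<0$ is symmetric. Thus
$$d\nu=\operatorname{sgn}(\chi)\,d\ell\quad\text{on }\{\chi\ne0\}. \tag{15}$$

**Step 1: sizes.** Since $0\le y\le g^2$,
$$|\ell_{st}-(t-s)|\le g(t)^2. \tag{16}$$
Define the clock $\omega_t=t+\ell_t$. Then $\omega_t\le3t\le1$.

By (14),
$$e^{\ell_t}a_1(t)=(g\delta^2)(t_0)+\int_{t_0}^te^{\ell}(g\delta^2)'\,ds-\int_{t_0}^te^\ell z_1\,d\nu .$$
Since $(g\delta^2)'\ge0$ and $g\le\delta^2$, we get $a_1=g\delta^2(1+O(t))$. This improves the second condition in (13).

Put $u=a_2/g$, $\lambda=a_1/g$ and $\mu=2g'/g=4t^{-3}$. Then $\tan\psi=u/\lambda$ and
$$du=dv-\mu\,dt+dq+\frac{d\ell^0}g,\qquad dq:=-u\Big(\frac\mu2\,dt+d\ell\Big)-\frac{z_2}g\,d\nu. \tag{17}$$
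Let $s$ be the last zero of $u$ in $[t_0,t]$. Since $\mu$ is decreasing,
$$u_t\le L(t-s)^{1/2}-\mu(t)(t-s)+Cg(t)\le Ct^3 .$$
So $u\mu$ is bounded. Together with the first equation of (14), this gives
$$|dq|+|d\lambda|\le C\,d\omega. \tag{18}$$

We also have $|a|\le Ct^3g$. The variable $y$ decreases unless one of the paraboloid constraints is active, and they are active at $t_0$. Therefore
$$y_t\le\sup_{t_0\le s\le t}\big(|a_s|^2+|z_s|^2\big)\le Ct^6g(t)^2 .$$
This improves the third condition in (13).

**Step 2: the gain.** We claim that
$$\int_{t_0}^t\sin^2\psi\,dv=2\log\frac{g(t)}{g(t_0)}+O\big(t+I(t)\big). \tag{19}$$

Let $G(u,\lambda)=u-\lambda\arctan(u/\lambda)$. Then $0\le G\le u$, $\partial_uG=\sin^2\psi$ and $|\partial_\lambda G|\le\pi/2$. By the chain rule and (18), $\int_{t_0}^t\sin^2\psi\,du=O(t)$. Moreover $\sin^2\psi\,d\ell^0=0$. Multiplying (17) by $\sin^2\psi$ therefore gives
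$$\int_{t_0}^t\sin^2\psi\,dv=\int_{t_0}^t\mu\,ds-\int_{t_0}^t\mu\cos^2\psi\,ds+O(t).$$

It remains to bound the last integral. Suppose that $t$ is not bad and $t-\delta(t)\ge t_0$. Integrate (17) over $[t-r,t]$, where $r$ attains the maximum in the definition of bad times. Using (16) and (18),
$$u_t\ge t^{-4}\delta(t)-2Lg(t)-Ct^{-3}\delta(t)-Cg(t)^2\ge\delta(t).$$
At such times $\cos^2\psi\le\lambda^2/u^2\le4\delta^2$.

The times with $t-\delta(t)<t_0$ lie in $[t_0,t_0+\delta(2t_0)]$. They contribute at most $4t_0^{-3}\delta(2t_0)\le Ct_0$ to $\int\mu\,ds$. Bad times contribute at most $4I(t)$. Hence $\int_{t_0}^t\mu\cos^2\psi\,ds\le Ct+4I(t)$, which proves (19).

**Step 3: $z$ stays almost perpendicular to $a$.** For an integer $j$ set
$$J_j=\Big[\frac1{j+2},\frac1j\Big]\cap[t_0,T^*],\qquad J_j'=\Big[\frac1{j+1},\frac1j\Big]\cap[t_0,T^*],\qquad h=e^{-2j^2}.$$
Only $j\ge1/T-1$ matters, so we may take $j$ large. The letter $Q$ denotes a quantity $Ce^{Cj}$, with $C$ changing from line to line. Thus $Qh^\varepsilon\to0$ as $j\to\infty$, for every $\varepsilon>0$.

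By (13) and Step 1, on $J_j$ we have
$$\frac hQ\le|z|\le Qh,\qquad\frac{h^{1/2}}Q\le|a|\le Qh^{1/2},\qquad\lambda\ge\frac1Q,\qquad\mu\le Q,\qquad\omega_{st}\le2\ell_{st}+h .$$

By (17), $u$ is the one-dimensional Skorokhod reflection of $v-\int\mu\,dt+q$. Its increments are bounded by the oscillation of that path. Using (18) and $\psi=\arctan(u/\lambda)$, we get
$$|\psi_{st}|\le Q\,\omega_{st}^\gamma\qquad\text{on }J_j. \tag{20}$$

Variation of constants gives
$$z_1(t)=e^{v_{st}}z_1(s)-\int_s^te^{v_{rt}}\,(z_1\,d\ell+a_1\,d\nu)_r .$$
With the equation for $z_2$, this yields $|z_{st}|\le Q(h\,\omega_{st}^\gamma+h^{1/2}\omega_{st})$. The angle $\vartheta$ stays in an interval of length less than $\pi$, so $|\vartheta_{st}|\le C|z_{st}|/|z_s|$. Consequently, on $J_j$,
$$|\vartheta_{st}|+|\chi_{st}|\le Qh^{1/2-\gamma}\,\omega_{st}^\gamma\qquad\text{when }\omega_{st}\le h. \tag{21}$$

We use the Young–Loève inequality [FV, Chapter 6] in the following form. If $|f_{st}|\le F\omega_{st}^\gamma$ and $|\tilde f_{st}|\le\tilde F\omega_{st}^\gamma$ throughout an interval, then on that interval
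$$\Big|\int_s^t(f-f_s)\,d\tilde f\Big|\le C_\gamma F\tilde F\,\omega_{st}^{2\gamma}. \tag{22}$$

Computing $d\vartheta=(z_1\,dz_2-z_2\,dz_1)/|z|^2$ from (14), we find
$$d\chi=d\Gamma-\frac{|a|}{|z|}\cos\chi\,d\nu,\qquad d\Gamma:=d\psi-\sin\vartheta\cos\vartheta\,dv .$$
By (20)–(22), $|\Gamma_{st}|\le Qh^\gamma$ when $\omega_{st}\le h$. Cutting any $[s,t]\subset J_j$ into such pieces gives
$$|\Gamma_{st}|\le Qh^\gamma(1+\omega_{st}/h)\le Qh^\gamma+Qh^{\gamma-1}\ell_{st}.$$
If $\chi$ has no zero in $(s,t)$, then (15) implies
$$\begin{aligned}|\chi_t|&\le|\chi_s|+Qh^\gamma+\big(Qh^{\gamma-1}-Q^{-1}h^{-1/2}\big)\ell_{st}\\&\le|\chi_s|+Qh^\gamma-h^{-1/4}\ell_{st}.\end{aligned} \tag{23}$$
The last inequality holds for large $j$ because $\gamma>1/2$.

Let $t\in J_j'$. We claim that $\chi$ has a zero in $J_j\cap[0,t]$. Otherwise $t_0<s:=1/(j+2)$, since $\chi_{t_0}=0$. Then (16) gives $\ell_{st}\ge(j+2)^{-2}-h$, and the right side of (23) is negative, which is impossible. Applying (23) from the last zero gives
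$$|\chi|\le Qh^\gamma\qquad\text{on }J_j'. \tag{24}$$
In particular $\chi_t=O(t)$, which improves the fourth condition in (13).

**Step 4: the rotation loses almost no length.** Let $\zeta=|z|\cos\chi$. This is the component of $z$ along $(-\sin\psi,\cos\psi)$. That vector is perpendicular to $a$, so the large term $a\,d\nu$ drops out of $d\zeta$:
$$d\zeta=-z_1\sin\psi\,dv-\zeta\,d\ell-\zeta\tan\chi\,d\psi .$$
Since $z_1=\zeta(\tan\chi\cos\psi-\sin\psi)$, we obtain
$$d\log\zeta=\sin^2\psi\,dv-d\ell-\tan\chi\,d\Theta,\qquad d\Theta:=d\psi+\sin\psi\cos\psi\,dv. \tag{25}$$

By (20) and (22), $|\Theta_{st}|\le Q\omega_{st}^\gamma$ on $J_j$. If $[s,t]\subset J_j'$ and $\omega_{st}\le h$, then (21), (22) and (24) give
$$\Big|\int_s^t\tan\chi\,d\Theta\Big|\le Qh^{2\gamma}+Qh^{1/2-\gamma}h^{2\gamma}\le Qh^{\gamma+1/2}.$$
Any subinterval of $J_j'$ is a union of at most $2/h$ such pieces. Its contribution is therefore at most
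$$Qh^{\gamma-1/2}=Ce^{Cj-(2\gamma-1)j^2}.$$
Summing over $j\ge1/t-1$ gives $\int_{t_0}^t\tan\chi\,d\Theta=O(t)$.

Finally, integrate (25). Use (19), $\zeta_{t_0}=cg(t_0)^2$, $\ell_t=O(t)$ and $\log\cos\chi_t=O(t)$. The result is (12). Since $I(T)\to0$ as $T\to0$, this improves the first condition in (13). Hence $T^*=T$. ∎

### 4.2. Solutions from the origin

Keep the assumptions on $w$, including $I(1)<\infty$, and fix $c\ge0$. Extend $w$ by $w_0$ to negative times. Let $t_n=1/n$, and let $v^n_t$ be the average of $w$ over $[t-g(t_n)^2,t]$. Then $v^n$ is $C^1$, has $\gamma$-Hölder constant at most $L$, and satisfies $\|v^n-w\|_\infty\le Lg(t_n)$. By Young's estimate, the lifts of $v^n$ are bounded in $\|\cdot\|_\alpha$ and converge in $\rho$ to the lift of $w$.

For large $n$, let $\xi^n=(x^n,k^n)$ be the solution on $[t_n,1]$ driven by $v^n$, with initial data (11) at $t_0=t_n$. Extend it as a constant to $[0,t_n]$. The extended pair is still admissible.

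Since $D$ is compact, Lemmas 1 and 2 bound the variations of $k^n$ and the $\alpha$-Hölder norms of the inputs. By Arzelà–Ascoli and Lemma 3, the $\xi^n$ lie in a compact set of continuous paths. This set depends on $w$ only through $L$.

Every limit point starts at the origin. By Lemma 4 it is a solution on each $[s,1]$ with $s>0$. Admissibility and (5) extend to $s=0$ by continuity, so it is a solution on $[0,1]$.

If $c>0$, the limit satisfies (12) on $(0,T]$, so $|z_t|/g(t)^2\to c$. If $c=0$, note that the domain and the equation are invariant under $z\mapsto-z$. Uniqueness for $C^1$ drivers then gives $z^n\equiv0$, so $z\equiv0$.

Thus the conclusion of part 1 holds whenever $w$ is Hölder of order above $1/2$ and $I(1)<\infty$.

### 4.3. The two signals

*Fractional Brownian motion.* Its paths are almost surely $\gamma$-Hölder for every $\gamma<H$. By stationarity of increments, time reversal and scaling,
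$$\mathbb P(t\text{ is bad})=\mathbb P\Big(\max_{[0,1]}w\le t^{-4}\delta(t)^{1-H}\Big).$$
Molchan's theorem [M] states that $\mathbb P(\max_{[0,1]}w\le\varepsilon)=\varepsilon^{(1-H)/H+o(1)}$ as $\varepsilon\downarrow0$. So the probability above decays faster than every power of $t$. Hence $\mathbb EI(1)<\infty$, which proves part 1.

*The deterministic path.* Write $w_t=P(t)\sin(e^{1/t})$ with $P(t)=t^{-10}\delta(t)$. We have $|w'_t|\le Ct^{-12}$ and $|w_t|\le C_Nt^N$ for every $N$. For $s\ge t/2$, interpolating these bounds gives $|w_{st}|\le C_\gamma(t-s)^\gamma$ for every $\gamma<1$. For $s<t/2$, the second bound suffices.

For small $t$, the phase $e^{1/t}$ changes by more than $2\pi$ on $[t-\delta(t),t]$, while $P$ changes by less than $\delta(t)$. Comparing with a time at which the sine equals $-1$, we see that a small bad $t$ satisfies
$$1+\sin(e^{1/t})\le2t^6 .$$
Substitute $x=e^{1/t}$, so that $t^{-3}\,|dt|=x^{-1}\log x\,dx$. In the $n$-th period of $\sin x$, the bad set has length $O((\log n)^{-3})$. Therefore
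$$I(1)\le C+C\sum_{n\ge2}\frac1{n(\log n)^2}<\infty .$$

### 4.4. Non-anticipating solutions

Let $w$ be fractional Brownian motion and fix $c\ge0$. Each $\xi^n$ is adapted to $w$. By §4.2, the laws of $(w,\xi^n)$ are tight. Let $\mathbb P_c$ be a subsequential limit.

The first marginal is the same for all $n$. Hence expectations converge, along the subsequence, for all bounded functions that are measurable in $w$ and continuous in $\xi$ [JM].

Apply this first to $1\wedge\inf_{n\ge N}\|\xi-\xi^n(w)\|_\infty$ for each $N$. It shows that, $\mathbb P_c$-almost surely, $\xi$ is a limit point of $(\xi^n(w))$. So $\xi$ solves (2) and $|z_t|/g(t)^2\to c$.

Apply it next to
$$F(\xi|_{[0,t]})\,\big(\Psi(w)-\mathbb E[\Psi(w)\mid w|_{[0,t]}]\big),$$
with $F$ bounded and continuous and $\Psi$ bounded and measurable. The expectation vanishes for each $n$, so it vanishes under $\mathbb P_c$. Thus $\xi$ is non-anticipating.

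The laws of $\xi$ under the measures $\mathbb P_c$ are distinct, so uniqueness in law fails. For $c>0$, the solution $\xi$ and its image under $z\mapsto-z$ are distinct and jointly non-anticipating, and they have the same noise and initial point. So pathwise uniqueness fails. This completes the proof of Theorem B. ∎
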